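\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\Gr}{\mathrm{Gr}}

\begin{document}

\title{From limit cycles to strange attractors without strong dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A limit cycle with shear is kicked at regular intervals, and the kicks are modulated smoothly at a second, Diophantine frequency. We prove that for almost every modulation, however small, the resulting deterministic system has a strange attractor for \emph{every} sufficiently large value of the shear and \emph{every} relaxation time in a prescribed compact range. The attractor carries an SRB measure that describes Lebesgue almost every orbit and mixes exponentially fast along the drive. The Jacobian need not be small, and the dimension of the attractor tends to that of the phase space as the shear grows. For $q$ oscillators there are at least $q$ positive Lyapunov exponents.
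\end{abstract}

\maketitle

\section{Introduction}

A kick displaces points from a limit cycle, shear makes the displaced points rotate at different speeds, and contraction brings them back. If the shear is strong, the cycle returns stretched and folded. One wants to know whether the result is chaos that lasts forever and is seen from almost every initial condition.

Wang and Young \cite{WY02,WY03} proved that this can happen. Ott and Stenlund \cite{OS} gave a criterion for general limit cycles in terms of a hyperbolicity factor, the product of kick amplitude and shear divided by the contraction rate. These results rest on the theory of rank one attractors \cite{BC,WY01,WY08} and inherit two restrictions from it. First, the time between kicks must be so long that the return map is a small perturbation of a circle map. Second, chaos is obtained only for a set of periods of positive measure. Numerical work \cite{LiY,Z} indicates that the first restriction is unnecessary. Removing it is difficult, because with moderate dissipation the attractor is thick and its tangencies are too numerous for the known methods of parameter exclusion. The theorem of Mora and Viana \cite{MV} allows moderate dissipation, but it yields small attractors of high period and says nothing about most orbits near the cycle.

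We show that both restrictions disappear when the kicks are modulated by a typical smooth function of a second frequency. The system remains deterministic and $C^\infty$, the drive has zero entropy, and the modulation may be arbitrarily small. We obtain an SRB measure with a basin of full measure for all large values of the shear. The attractors have almost full dimension and may have any number of unstable directions. The problem for exactly periodic kicks and moderate dissipation remains open.

Much more is known when the drive is itself chaotic \cite{V} or random. Positive exponents have been established for randomly perturbed maps with strong stretching \cite{LS,BXY17,BXY18} and for oscillators driven by white noise \cite{ELR,CE,Bax}. Dolgopyat, Fayad and Okunev \cite{DFO} take a step from random to deterministic drives: they repeat a random sequence of surface maps periodically and obtain mixing for a time exponential in its length. In the area-preserving case, where the invariant measure is given in advance, proofs of positive metric entropy for the standard map have recently appeared \cite{OAI,Sl}.

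Our proof replaces noise by a smooth function one scale at a time. At each stage the coarse part of the modulation is frozen and the next scale acts as independent noise. We show that freezing this scale as well costs a summable amount in the rate of mixing. The failure probability is so small that all parameters can be treated at once. Multiscale random variations of a quasi-periodic function were used for Schr\"odinger operators by Chan \cite{Ch} and Chulaevsky \cite{Chu}. The control of high frequencies in a negative Sobolev norm by an averaged symbol follows Bedrossian, Flynn and Punshon-Smith \cite{BFP} and DeWitt and Dolgopyat \cite{DD}. The principle that exponentially fast limits of volume are SRB measures is due to Ben Ovadia and Rodriguez Hertz \cite{BR}; we derive the version we need from a theorem of Burguet \cite{Bu}.

\section{Statement of results}

Write $\T=\R/\Z$. All maps are $C^\infty$. We fix a Diophantine number $\om$, so that $\operatorname{dist}(j\om,\Z)\ge cj^{-C}$ for all $j\ge1$. Consider the system
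\begin{equation}\label{e:flow}
\frac{d\theta}{dt}=\Omega+\sigma h(y),\qquad \frac{dy}{dt}=Y(y),\qquad x=(\theta,y)\in\T^q\times\R^{d-q},
\end{equation}
where $h(0)=0$, $Y(0)=0$, and the eigenvalues of $A=DY(0)$ have negative real parts. For $q=1$ the set $\{y=0\}$ is a limit cycle. For larger $q$ it is an attracting torus, such as a product of $q$ limit cycles. The number $\sigma$ is the shear factor. The shear accumulated in time $T$ is described by the matrix
\[
\Sigma_T=Dh(0)\int_0^Te^{tA}\,dt .
\]
We shall assume that it has rank $q$. For a limit cycle this just means $Dh(0)\ne0$.

At time $jT$ we apply the instantaneous kick $x\mapsto x+F(z+j\om,x)$, where $z\in\T$ is the initial phase of the modulation. Let $G_z$ be the kick with phase $z$ followed by the time-$T$ map of \eqref{e:flow}. The forced system is the map
\[
\cG(z,x)=(z+\om,G_z(x)),\qquad\text{and we write}\quad G_z^n=G_{z+(n-1)\om}\circ\dots\circ G_z .
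\]
The term \emph{strange attractor} refers to properties (SA1)--(SA4) of Section~\ref{s:theory}. They say that almost every orbit has a positive Lyapunov exponent, that almost every orbit is distributed according to one ergodic SRB measure $\mu$, that correlations decay exponentially along the drive, and that the sections $\mu_z$ of $\mu$ have dimension at least $d-2\al$. Here $\al>0$ can be taken as small as we like.

In a function space, `almost every' is meant in the sense of prevalence \cite{HSY,OY}. A subset of a separable Fr\'echet space is \emph{prevalent} if it contains a Borel set all of whose translates have full measure for some fixed Borel probability measure. Prevalent sets are dense, and a countable intersection of prevalent sets is prevalent. A property holds for almost every $F\in\cU$ if the set where it holds, together with the complement of $\cU$, is prevalent.

\begin{maintheorem}\label{t:1}
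Let $I\subset(0,\infty)$ be a compact interval such that $\Sigma_T$ has rank $q$ for $T\in I$. There are a tubular neighborhood $M$ of $\{y=0\}$ and a $C^1$ neighborhood $\cU$ of $0$ in $C^\infty(\T\times\T^q\times\R^{d-q},\R^d)$ such that almost every $F\in\cU$ has the following property. For every $\al>0$ there is $\sigma_0$ such that for all $\sigma\ge\sigma_0$, all $T\in I$ and all $\Omega\in\R^q$,
\begin{enumerate}[(1)]
\item $\cG$ has a strange attractor in $\T\times M$ satisfying \textup{(SA1)--(SA4)};
\item its SRB measure $\mu$ has at least $q$ positive Lyapunov exponents, and its entropy satisfies $|h_\mu-q\log\sigma|\le\al\log\sigma$.
\end{enumerate}
\end{maintheorem}

For the linear shear model, which in the plane is Zaslavsky's system \cite{Z}, it suffices to modulate a single number. Consider
\begin{equation}\label{e:lin}
\frac{d\theta}{dt}=1+\sigma\langle\beta,y\rangle,\qquad\frac{dy}{dt}=\lambda Ay,\qquad(\theta,y)\in\T\times\R^{d-1},
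\end{equation}
with $\beta\ne0$ and $A$ as above. Fix a kick profile $F:\T\to\R^{d-1}$ such that
\begin{equation}\label{e:type}
F''(\theta),F'''(\theta),\dots\ \text{ span }\R^{d-1}\text{ for every }\theta .
\end{equation}
This holds for every analytic curve not contained in an affine hyperplane, for example for $\sin2\pi\theta$ when $d=2$. At time $jT$ apply the kick
\begin{equation}\label{e:kick}
(\theta,y)\mapsto\big(\theta+g_j,\ y+\varepsilon F(\theta+g_j)\big),\qquad g_j=g(z+j\om).
\end{equation}
The periodically kicked system is the case $g=0$.

\begin{maintheorem}\label{t:2}
Almost every $g\in C^\infty(\T,\R)$ has the following property. For every compact interval $I\subset(0,\infty)$ and every $\al>0$ there is $\La_0$ such that, for all positive $\varepsilon,\sigma,\lambda,T$ with
\[
\La=\frac{\varepsilon\sigma}{\lambda}\ge\La_0\qquad\text{and}\qquad\lambda T\in I,
\]
the system \eqref{e:lin}, \eqref{e:kick} satisfies \textup{(SA1)--(SA4)} in a region $\T\times M$ that every orbit enters. Moreover $|h_\mu-\log\La|\le\al\log\La$.
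\end{maintheorem}

\begin{remark}
The number $\La$ is the hyperbolicity factor of \cite{OS}. There $\La$ is fixed first and $T$ is then taken very large. Here the range of the Jacobian $e^{\lambda T\operatorname{tr}A}$ is fixed first, and it may be as close to $1$ as we please.
\end{remark}

\begin{remark}
The conclusion is false for $g=0$. In the plane, choose $\theta$ where $\La F'(\theta)$ is small and has the appropriate sign. Adjusting $T$ modulo $1$, with $\lambda T$ and $\La$ fixed, produces an attracting fixed point with this phase. Theorem~\ref{t:2} says that a typical modulation closes all such windows simultaneously once $\La$ is large.
\end{remark}

\begin{remark}
By Sternberg's theorem, every attracting hyperbolic planar cycle has the form \eqref{e:flow} in suitable coordinates. So does every attracting cycle in $\R^d$ with positive nonresonant multipliers. Large $\sigma$ means that the isochrons are nearly tangent to the cycle in coordinates in which the kick has bounded derivatives.
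\end{remark}

\section{Derivation of the time-$T$ map}\label{s:map}

\subsection{A common normal form}\label{ss:nf}

A linear change of $y$ makes $\langle Ay,y\rangle<0$ for $y\neq0$. We transplant both systems to the torus $X=\T^d$ and add a small control $u\in\R^N$ to the kick. In both cases we obtain diffeomorphisms
\begin{equation}\label{e:nf}
f_{p,z,u}=S\circ K,\qquad S(\theta,y)=(\theta+\La H(y),y),
\end{equation}
which agree with the true maps on $M=\T^q\times\cD$, where $\cD$ is a closed disk centered at $0$.

\emph{Theorem \ref{t:1}.} Put $\La=\sigma$ and $p=(\La,T,\Omega T\bmod1)$. Cut off $Y$ and $h$ outside $\{|y|\le1/4\}$, let $e^{tY}$ be the flow of $Y$, and put $H(y)=\int_0^Th(e^{-tY}y)\,dt$. Then $DH(0)=\Sigma_Te^{-TA}$. Choose $\cD$ so small that on $3\cD$ the forward flow is a contraction and $DH$ has rank $q$ for all $T\in I$. Let $V_1,\dots,V_N$ be the coordinate vector fields multiplied by the functions $1$, $\cos2\pi x_i$ and $\sin2\pi x_i$. Their $1$-jets span all $1$-jets at every point. The map $K$ is the kick
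\[
x\mapsto x+F(z,x)+\sum u_iV_i(x),
\]
with $F$ cut off between $2\cD$ and $3\cD$, followed by $(\theta,y)\mapsto(\theta+\Omega T,e^{TY}y)$. We let $\cU$ be the open set of $F$ whose $C^1$ norm over $3\cD$ is less than a small constant.

\emph{Theorem \ref{t:2}.} Put $\tau=\lambda T$, $p=(\La,\tau,T\bmod1)$ and $q=N=1$. Measure $y$ in units of a large fixed multiple of $\varepsilon$. After multiplying $F$ and $\beta$ by constants, the kick is $y\mapsto y+F(\theta)$ with $F$ small. Let $\cD$ have radius $1/8$. On $M$ we have
\[
K(\theta,y)=\big(\phi+T,\ e^{\tau A}(y+F(\phi))\big),\quad\phi=\theta+g(z)+u,\qquad H(y)=\Big\langle\beta,\int_0^\tau e^{-tA}y\,dt\Big\rangle .
\]
We extend these maps to $X$ by cutting off $Ay$ and $H$ outside $\{|y|\le1/4\}$.

In both cases the following hold for small $u$, uniformly in $p$ and $z$.
\begin{enumerate}[\bf({A}1)]
\item The derivatives of $K$, $K^{-1}$ and $H$ in all variables are bounded independently of $\La$.
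\item $DH$ has rank $q$ on a neighborhood of $\cD$.
\item For some fixed $\kappa<1$, the $y$-component of $K$ maps $M$ into $\kappa\cD$ and is $\kappa$-Lipschitz in $y$ on $M$.
\end{enumerate}

\subsection{Mean-square norms}

Fix $0<\al\le1/4$. For a distribution $\rho$ on $X$ put
\[
\|\rho\|_s^2=\sum_{\xi\in\Z^d}\max(1,|\xi|)^{2s}|\hat\rho(\xi)|^2,\qquad\|\rho\|=\|\rho\|_{-\al}.
\]
We identify densities with measures and write $f_*\rho$ for the pushforward. Let $\cH$ be the closure in $H^{-\al}$ of the $L^2$ functions supported in $M$ with integral zero.

By a random diffeomorphism we mean a smooth family indexed by a random point of a cube. Let $\Gr_i$ be the Grassmannian of $i$-planes of covectors, represented by unit decomposable $i$-covectors $\Xi$. Define
\begin{gather*}
w_i(f;x,\Xi)=|\det Df(x)|^{-1}\,\big|\wedge^iDf(x)^{-\mathsf T}\,\Xi\big|^{-2\al},\\
W_i(f)=\sup_{x\in M,\ \Xi\in\Gr_i}\E\,w_i(f;x,\Xi),\qquad Q(f)=\sup_{\rho\in\cH,\ \|\rho\|=1}\E\|f_*\rho\|^2 .
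\end{gather*}
Both $W_i$ and $Q$ are submultiplicative under composition of independent maps that send $M$ into itself. If $\|D\psi^{\pm1}\|\le B$ with $B\ge2$, then $\psi_*$ has norm at most $B^C$ on $H^{-\al}$, by duality and interpolation between $L^2$ and $H^1$. Hence, even if $\psi$ depends on $f$,
\begin{equation}\label{e:stab}
Z(\psi\circ f)\le B^CZ(f)\qquad\text{for }Z=Q\text{ or }W_i .
\end{equation}

The next lemma, proved in the appendix, shows that $W_1$ is the high-frequency part of $Q$.

\begin{lemma}\label{l:G}
There are $r$ and $C$, depending only on $d$ and $\al$, with the following property. Let $f$ be a random diffeomorphism, and let $b\ge0$ be a smooth function on $\R^d$ that agrees for $|\xi|\ge1$ with a function $b_\infty$ homogeneous of degree $-2\al$. Suppose that $b$ and the derivatives of order at most $r$ of $b$, $f$ and $f^{-1}$ are bounded by $B\ge2$. Let $M'$ be $M$ or $X$, and put
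\[
W=\sup_{x\in M',\ |\xi|=1}\E\big[|\det Df(x)|^{-1}b_\infty(Df(x)^{-\mathsf T}\xi)\big].
\]
Then for $\rho\in L^2$ supported in $M'$,
\[
\E\sum_\xi b(\xi)|\widehat{f_*\rho}(\xi)|^2\le(W+B^{-1})\|\rho\|^2+B^C\|\rho\|_{-1/2}^2 .
\]
Moreover $W_1(f)\le Q(f)$.
\end{lemma}

\section{Theory of quasi-periodically driven attractors}\label{s:theory}

\subsection{The random modulation}

Define scales by
\[
s_1=2,\qquad s_{\ell+1}=s_\ell^{20},\qquad\de_\ell=e^{-s_\ell}.
\]
By \emph{noise of size $\de$} we mean a sequence of independent vectors, each uniformly distributed on $[-\de,\de]^N$. We use the maximum norm on $\R^N$.

Let $R_\ell$ be the least integer with $\operatorname{dist}(j\om,\Z)>2/R_\ell$ for $1\le j\le s_{\ell+4}$. The pigeonhole principle and the Diophantine condition give $s_{\ell+4}\le R_\ell\le s_\ell^C$. Fix a smooth function $\vartheta$ supported in $(-1,1)$ with $\sum_{i\in\Z}\vartheta(t-i)^2=1$. Let $\zeta_{\ell,i}$, for $\ell\geq1$ and $i\in\Z/R_\ell\Z$, be independent standard Gaussian vectors in $\R^N$. Let $\Psi$ be twice the normal distribution function minus one, applied to each coordinate. Put
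\[
g_\ell(z)=\de_\ell\,\Psi\Big(\sum_{i\in\Z}\vartheta(R_\ell z-i)\,\zeta_{\ell,i}\Big).
\]
The argument of $\Psi$ is standard Gaussian, and points more than $2/R_\ell$ apart use different variables $\zeta_{\ell,i}$. Therefore
\begin{equation}\label{e:iid}
\text{for each }z,\text{ any }s_{\ell+4}\text{ consecutive values }g_\ell(z+j\om)\text{ are noise of size }\de_\ell .
\end{equation}
Outside an event of probability $2NR_\ell e^{-R_\ell^2/2}$ we have $|\zeta_{\ell,i}|\le R_\ell$ for all $i$, and then $\|g_\ell\|_{C^j}\le C_j\de_\ell R_\ell^{2j}$ for all $j$. So $\sum g_\ell$ converges in $C^\infty$ almost surely. For large $\ell_0$,
\begin{equation}\label{e:lip}
\sum_{\ell\ge\ell_0}\sup|g_\ell'|\le1
\end{equation}
with probability at least $1-\de_{\ell_0+1}$.

\subsection{Hypotheses and conclusions}

Fix a level $\ell_0$ and put $B=\exp(s_{\ell_0+1}^2)$. Consider any smooth family of diffeomorphisms $f_{p,z,u}$ of $X$, where $z\in\T$, $|u|\le3\de_{\ell_0}$, and $p$ ranges over a compact box $\cP$ of diameter at most $B$. For a sequence $u=(u_j)$ write
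\[
f^{j,n}_{u}=f_{p,z+(n-1)\om,u_{n-1}}\circ\dots\circ f_{p,z+j\om,u_j}.
\]
We assume the following for all $p$ and $z$.

\begin{enumerate}[\bf(H1)]
\item \textbf{Regularity.} Each map sends $M$ into its interior. The derivatives of order at most $r$ of the maps and their inverses, in all variables, are bounded by $B$.

\item \textbf{Noise forgets the initial condition.} For $i\in\{1,q\}$ there is a probability measure $\nu$ on $M\times\Gr_i$, depending only on $p$, with the following property. If $n\ge3$, $|u_j|\le2\de_{\ell_0}$, $v$ is noise of size $\de\le\de_{\ell_0+1}$, and $v'=(1+1/n)v$, then
\[
W_i(f^{0,n}_{u+v})\le(nB/\de)^{K_0}\sum_{j=1}^2\int\E\,w_i(f^{j,n}_{u+v'};\cdot)\,d\nu .
\]

\item \textbf{Mixing at the first scale.} There are $\chi,\chi'$ with $0<\chi\le\min(1,\chi')$ such that, if $|u_j|\le2\de_{\ell_0+1}$ and $v$ is noise of size $\de_{\ell_0}$, then for all $n$
\[
Q(f^{0,n}_{u+v})\le\de_{\ell_0+1}^{-1}e^{-\chi n},\qquad W_q(f^{0,n}_{u+v})\le\de_{\ell_0+1}^{-1}e^{-\chi'n}.
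\]
\end{enumerate}

\begin{theorem}\label{t:abs}
Assume \textup{(H1)--(H3)}, with $\ell_0$ larger than a constant depending only on $d$, $q$, $N$, $\dim\cP$, $K_0$, $\al$, $\chi$ and $\om$. Let $G_z=f_{p,z,u(z)}$, where $u(z)=\sum_{\ell\ge\ell_0}g_\ell(z)$. With probability at least $1-3\de_{\ell_0+1}$, the map $\cG$ satisfies \textup{(SA1)--(SA4)} for every $p\in\cP$, and the Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ of $DG^n_z$ with respect to $\mu$ satisfy
\begin{equation}\label{e:exp}
\sum_{i=1}^d\lambda_i-2\al\sum_{i>d-q}\lambda_i\ge\chi'-1 .
\end{equation}
\end{theorem}

The four properties are as follows.
\begin{enumerate}[\bf({SA}1)]
\item \textbf{Positive Lyapunov exponent.} For Lebesgue almost every $(z,x)\in\T\times M$ we have $\liminf\frac1n\log\|DG_z^n(x)\|>0$.

\item \textbf{SRB measure and basin.} There is an ergodic $\cG$-invariant probability measure $\mu=\int\de_z\times\mu_z\,dz$ with a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. The empirical measures of Lebesgue almost every point of $\T\times M$ converge to $\mu$.

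\item \textbf{Exponential mixing along the drive.} For almost every $z$ and all H\"older functions $\varphi,\psi$ on $M$,
\[
\Big|\int\varphi\cdot(\psi\circ G_z^n)\,d\mu_z-\int\varphi\,d\mu_z\int\psi\,d\mu_{z+n\om}\Big|\le C(z,\varphi,\psi)e^{-c'n},
\]
where $c'>0$ depends on $\varphi,\psi$ only through their H\"older exponent.

\item \textbf{Dimension.} For almost every $z$ we have $\mu_z\in H^{-\al}$, and every Borel set of positive $\mu_z$-measure has Hausdorff dimension at least $d-2\al$.
\end{enumerate}

The rest of this section proves Theorem~\ref{t:abs}. Until further notice, constants $C$ depend only on the quantities listed in its statement. A composition of $n$ of our maps has derivatives of order at most $r$ bounded by $B^{Cn}$. In particular (H3) forces $\chi'\le C\log B$.

\subsection{Freezing one scale}

Put $\bar g_\ell=\sum_{\ell_0\le j<\ell}g_j$, $\chi_Q=\chi$ and $\chi_{W_q}=\chi'$. Consider the following property of $\bar g_\ell$.

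\smallskip\noindent
$(\mathrm I_\ell)$\quad For all $p,z,n$, all $u$ with $|u_j-\bar g_\ell(z+j\om)|\le2\de_{\ell+1}$, and noise $v$ of size $\de_\ell$,
\[
Z(f^{0,n}_{u+v})\le\de_{\ell+1}^{-1}e^{-(\chi_Z-\epsilon_\ell)n}\qquad(Z=Q,\ W_q).
\]
Here $\epsilon_{\ell_0}=0$ and $\epsilon_{\ell+1}=\epsilon_\ell+C/s_{\ell+1}$, with $C$ determined in the next proof. Thus $\epsilon_\ell\le\chi/2$ if $\ell_0$ is large. Property $(\mathrm I_{\ell_0})$ is (H3).

\begin{proposition}\label{p:step}
Condition on $\bar g_\ell$, and suppose that $(\mathrm I_\ell)$ holds. The probability that \eqref{e:lip} holds and $(\mathrm I_{\ell+1})$ fails is at most $\de_{\ell+1}$.
\end{proposition}

\begin{proof}
Put $s=s_{\ell+1}$ and $m=s^4$, so that $\log B\le s^2$. Fix $p$ and $z$. Let $u_j=\bar g_{\ell+1}(z+j\om)$, and let $v$ be noise of size $\de_{\ell+1}$. The quantities $Q$ and $W_i$ are computed by averaging over $v$, so they are functions of $g_\ell$. We write $\E_\ell$ for expectation over $g_\ell$.

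\emph{Step 1: high frequencies.} By \eqref{e:iid}, the samples of $g_\ell$ are noise of size $\de_\ell$. The sequence $v'$ in (H2) is bounded by $2\de_{\ell+1}$. We can therefore apply $\E_\ell$ to (H2) and use $(\mathrm I_\ell)$ for each fixed $v'$. Since $W_1\le Q$, for $3\le n\le m^2$ we obtain
\begin{equation}\label{e:s1}
\E_\ell W_1(f^{0,n}_{u+v})\le e^{Cs^2-(\chi-\epsilon_\ell)n},\qquad\E_\ell W_q(f^{0,n}_{u+v})\le e^{Cs^2-(\chi'-\epsilon_\ell)n}.
\end{equation}

\emph{Step 2: all frequencies.} Divide $[0,m^2)$ into $m$ intervals of length $m$. Let $T_j$ be the pushforward by the composition over the $j$th interval, and let $U_j$ be $2e^{-m}$ plus the value of $W_1$ for this composition. Let $\cH'$ consist of the $\rho\in\cH$ whose Fourier coefficients vanish for $|\xi|\le B^{C'm}$. If $C'$ is large, Lemma~\ref{l:G} gives
\[
\E_v\|T_j\rho\|^2\le U_j\|\rho\|^2\qquad(\rho\in\cH').
\]
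Let $\Pi'$ be the orthogonal projection of $\cH$ onto $\cH'$. The projection $\Pi=1-\Pi'$ has rank at most $B^{Cm}$ and does not depend on $g_\ell$. We have
\[
T_m\cdots T_1=(T_m\Pi')\cdots(T_1\Pi')+\sum_{i=1}^mT_m\cdots T_i\,\Pi\,(T_{i-1}\Pi')\cdots(T_1\Pi').
\]
For $i\le m$ put $L_i=\sum_e\E_v\|T_m\cdots T_ie\|^2$, where $e$ runs over an orthonormal basis of the range of $\Pi$. Put $L_{m+1}=1$. By the Cauchy--Schwarz inequality and the independence of $v$ on different intervals,
\[
Q(f^{0,m^2}_{u+v})\le(m+1)\sum_{i=1}^{m+1}L_i\prod_{j<i}U_j .
\]
The factors of each summand depend on disjoint sets of samples of $g_\ell$, so they are independent. Property $(\mathrm I_\ell)$, applied for fixed $v$ and $e$, gives $\E_\ell L_i\le B^{Cm}e^{s-(\chi-\epsilon_\ell)m(m+1-i)}$. Together with \eqref{e:s1}, this yields
\begin{equation}\label{e:s2}
\E_\ell Z(f^{0,m^2}_{u+v})\le e^{Cs^6-(\chi_Z-\epsilon_\ell)m^2}\qquad(Z=Q,\ W_q).
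\end{equation}

\emph{Step 3: all parameters.} Divide $[0,s^{16})$ into $s^8$ blocks of length $m^2=s^8$. Call a block \emph{bad} if the composition over it has $Z>e^{s^7-(\chi_Z-\epsilon_\ell)s^8}$ for $Z=Q$ or $Z=W_q$. By \eqref{e:s2} a block is bad with probability at most $e^{-s^7/2}$, and by \eqref{e:iid} the blocks are independent. So the probability that at least $s^5$ blocks are bad is at most
\[
(s^8e^{-s^7/2})^{s^5}\le e^{-s^{12}/3}.
\]
Choose an $e^{-s^{11}}$-dense subset of $\cP\times\T$ with at most $e^{Cs^{11}}$ points. With probability at least $1-e^{-s}$, each of these points has fewer than $s^5$ bad blocks.

Assume this and \eqref{e:lip}. Take any $(p,z)$ and any $u$ with $|u_j-\bar g_{\ell+1}(z+j\om)|\le2\de_{\ell+2}$. These data are within $3e^{-s^{11}}$ of the data at a point of the dense subset. Since $B^{Cm^2}\le e^{Cs^{10}}$, the two compositions over any block, taken with the same $v$, differ by a diffeomorphism $\psi$ with $\|D\psi^{\pm1}\|\le2$. By \eqref{e:stab} their values of $Z$ differ by a bounded factor. On a bad block we use the trivial bound $Z\le e^{Cs^{10}}$. Submultiplicativity gives
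\[
Z(f^{0,s^{16}}_{u+v})\le e^{Cs^{15}-(\chi_Z-\epsilon_\ell)s^{16}}=e^{-(\chi_Z-\epsilon_{\ell+1})s^{16}} .
\]
This holds for all $z$, so it can be iterated. A final incomplete stretch of fewer than $s^{16}$ steps costs at most $e^{Cs^{18}}\le\de_{\ell+2}^{-1}$. This proves $(\mathrm I_{\ell+1})$.
\end{proof}

It follows that \eqref{e:lip} and all the properties $(\mathrm I_\ell)$ hold on an event $\mathcal E$ of probability at least $1-3\de_{\ell_0+1}$.

\subsection{Removing the noise}

From now on constants may depend on the family. Fix a smooth probability density $\rho_0$ on $X$ that is positive exactly on the interior of $M$. Put
\[
\rho_{j,z}=(G^j_{z-j\om})_*\rho_0,\qquad\varpi(L)=|\det L|^{-1}\|\wedge^qL^{-1}\|^{-2\al}.
\]
Note that $\|Df\|^{-(d-2\al q)}\le\varpi(Df)\le w_q(f;\cdot)$. Define
\[
\Phi_n(p,z)=e^{(\chi'-\chi)n}\int\varpi(DG^n_z)\,\rho_0\,dx+\max_{0\le j\le n^2}\ \sup_{\|\varphi\|_{C^{d+2}}\le1}\big\|(G^n_z)_*\big[(\varphi-\rho_{j,z}(\varphi))\rho_{j,z}\big]\big\|^2 .
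\]

\begin{proposition}\label{p:det}
Let $c=\chi/8$. Almost surely on $\mathcal E$ there is $n_0$ such that
\begin{equation}\label{e:star}
\operatorname{Leb}\{z:\Phi_n(p,z)>e^{-2cn}\}\le n^{-10}\qquad\text{for all }n\ge n_0\text{ and all }p\in\cP .
\end{equation}
\end{proposition}

\begin{proof}
For large $n$ choose $\ell$ with $s_{\ell+1}^2\le n<s_{\ell+2}^2$. Condition on all levels other than $\ell$, and suppose that $(\mathrm I_\ell)$ holds. The finer levels add up to at most $2\de_{\ell+1}$, and $2n^{14}\le s_{\ell+4}$. Hence, for fixed $(p,z)$ and during $2n^{14}$ steps, the maps $G_{z+j\om}$ are independent random maps to which $(\mathrm I_\ell)$ applies.

The first term of $\Phi_n$ then has expectation at most $e^{\sqrt n-\chi n/2}$. For the second term, write
\begin{equation}\label{e:tel}
\rho_{i+1,z}-\rho_{i,z}=(G^i_{z-i\om})_*\big[(G_{z-(i+1)\om})_*\rho_0-\rho_0\big].
\end{equation}
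The bracket is a bounded element of $\cH$ that is independent of $G^i_{z-i\om}$. Summing over $i$ gives $\E\|\rho_{j,z}\|^2\le Ce^{\sqrt n}$. Now expand $\varphi$ in the characters $e_\xi$; its coefficients are $O((1+|\xi|)^{-d-2})$. The function $(e_\xi-\rho_{j,z}(e_\xi))\rho_{j,z}$ lies in $\cH$, is independent of $G^n_z$, and has norm at most $C(1+|\xi|)\|\rho_{j,z}\|$. Minkowski's inequality and $(\mathrm I_\ell)$ give
\[
\E\,\Phi_n(p,z)\le Cn^2e^{2\sqrt n-\chi n/2}\le e^{-\chi n/3}.
\]

The variables $\Phi_n(p,z+2in^2\om)$, $0\le i<n^{12}$, involve disjoint sets of times and are therefore independent. The probability that at least $n^2$ of them exceed $\frac12e^{-2cn}$ is at most $(2n^{12}e^{-\chi n/12})^{n^2}$. Under \eqref{e:lip}, the function $\Phi_n$ has Lipschitz constant at most $e^{Cn^2}$ in $(p,z)$. Indeed, it is formed from $C^1$ densities by at most $2n^2$ of our maps. Take a union bound over an $e^{-C'n^2}$-dense subset of $\cP\times\T$, with $C'$ large. The resulting probabilities are summable in $n$.

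So almost surely on $\mathcal E$, for all large $n$ and \emph{all} $(p,z)$, at most $n^2$ of these $n^{12}$ values exceed $e^{-2cn}$. Integration over $z$ gives \eqref{e:star}.
\end{proof}

\subsection{Proof of (SA1)--(SA4)}\label{ss:SA}

The remaining argument is deterministic and uses only \eqref{e:star}. Fix $p$. By the Borel--Cantelli lemma, almost every $z$ satisfies
\begin{equation}\label{e:good}
\Phi_n(p,z+j\om)\le e^{-2cn}\qquad\text{for all large }n\text{ and all }|j|\le n^2 .
\end{equation}
Let $z$ be such a point.

\emph{The measure and its dimension.} Each $G_z$ maps $M$ into its interior. So the bracket in \eqref{e:tel} has the form $(\varphi-\rho_0(\varphi))\rho_0$ with $\varphi$ bounded in $C^{d+2}$. By \eqref{e:good}, the probability measures $\rho_{n,z+j\om}$ converge in $H^{-\al}$ as $n\to\infty$, and their limits satisfy
\begin{equation}\label{e:conv}
\|\rho_{n,z+j\om}-\mu_{z+j\om}\|\le C(z)e^{-cn}\qquad(0\le j\le n^2).
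\end{equation}
Clearly $(G_z)_*\mu_z=\mu_{z+\om}$, so $\mu=\int\de_z\times\mu_z\,dz$ is invariant. A measure in $H^{-\al}$ has finite $(d-2\al)$-energy. Frostman's criterion gives (SA4).

\emph{Correlations.} Let $\pi$ be $\rho_0$ or $\mu_z$, and put $\pi_j=(G^j_z)_*\pi$. We claim that
\begin{equation}\label{e:cor}
\big\|(G^n_{z+j\om})_*[(\varphi-\pi_j(\varphi))\pi_j]\big\|\le C(z)e^{-cn}\|\varphi\|_{C^{d+2}}\qquad(0\le j\le n^2).
\end{equation}
For $\pi=\rho_0$ this follows from \eqref{e:good}, because $\pi_j=\rho_{j,z+j\om}$. For $\pi=\mu_z$, note first that $\|\mu_{z+j\om}\|\le C(z)e^{Cn}$ by \eqref{e:conv}. Replacing $\mu_{z+j\om}$ by $\rho_{n^2,z+j\om}$ therefore changes the left side by at most $C(z)e^{Cn-cn^2}\|\varphi\|_{C^{d+2}}$, and \eqref{e:good} applies again. Taking $j=0$ gives (SA3) for smooth observables. Mollification at an exponentially small scale gives it for H\"older observables.

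\emph{Basin and ergodicity.} Let $\psi$ be smooth on $\T\times X$, and regard $\psi_j=\psi\circ\cG^j(z,\cdot)$ as random variables under $\pi$. By \eqref{e:cor}, the covariance of $\psi_j$ and $\psi_{j+n}$ is $O(e^{-cn})$ when $n\ge\sqrt j$. So $\sum_{j<J}\psi_j$ has variance $O(J^{3/2})$. Chebyshev's inequality along $J=i^4$ and the boundedness of $\psi$ give
\[
\frac1J\sum_{j<J}(\psi_j-\pi(\psi_j))\to0\qquad\pi\text{-almost everywhere.}
\]
By \eqref{e:conv}, $\pi(\psi_j)=\mu_{z+j\om}(\psi(z+j\om,\cdot))+O(e^{-cj})$. For almost every $z$ the averages of these numbers converge to $\mu(\psi)$, by the ergodic theorem for the rotation. Thus both Lebesgue almost every point of $\T\times M$ and $\mu$-almost every point are generic for $\mu$. In particular $\mu$ is ergodic.

\emph{Exponents.} The first term of $\Phi_n$ and the Borel--Cantelli lemma show that, Lebesgue almost everywhere,
\[
\varpi(DG^n_z(x))\le e^{-(\chi'-\chi+c)n}\qquad\text{for large }n.
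\]
This gives (SA1). At a point generic for $\mu$, the upper growth rate of a continuous subadditive cocycle is at most its growth rate with respect to $\mu$. Applying this to $\log\|DG^n_z\|$ and to $-\log\varpi(DG^n_z)$, we get $\lambda_1>0$ and \eqref{e:exp}.

\emph{The SRB property.} We use two known theorems for the $C^\infty$ diffeomorphism $\cG$ of $\T\times X$.
\begin{itemize}
\item For Lebesgue almost every point, some limit of its empirical measures has entropy at least $\limsup\frac1n\log\|\wedge^iD\cG^n\|$, evaluated at that point, for every $i$ \cite{Bu}.
\item The entropy of an ergodic measure is at most the sum of its positive exponents. Equality implies that its conditional measures on unstable manifolds are absolutely continuous \cite{Ru,LeY}.
\end{itemize}
The exponents of $\cG$ are $\lambda_1,\dots,\lambda_d$ and $0$. Let $i$ be the number of positive ones, let $L$ be their sum, and put $\mathcal A^m=\wedge^iDG^m_z(x)$. Since $\|\wedge^iD\cG^m\|\ge\|\mathcal A^m\|$, it suffices to prove that
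\begin{equation}\label{e:goal}
\limsup\tfrac1n\log\|\mathcal A^n\|\ge L\qquad\text{Lebesgue almost everywhere on }\T\times M.
\end{equation}
We use an elementary form of the avalanche principle of \cite{GS}. Let $r_m$ be the ratio of the second singular value of $\mathcal A^m$ to the first, with $r_m=0$ if $i=d$. Put $\gamma=\lambda_i/2$ and
\[
\Theta_m=\big|\tfrac1m\log\|\mathcal A^m\|-L\big|+\big|\tfrac1m\log\|\mathcal A^{2m}\|-2L\big|+\min(1,e^{\gamma m}r_m).
\]
These functions are uniformly bounded and $e^{Cm}$-Lipschitz in $x$, and $\mu(\Theta_m)\to0$ by Oseledets' theorem. By \eqref{e:conv} and dominated convergence in $z$, there is $J_0$ such that
\[
\iint\Theta_m\circ\cG^{jm}\,\rho_0\,dx\,dz\to0\quad\text{as }m\to\infty,\qquad\text{for each }j\ge J_0 .
\]
Fix $J$, and fix $0<\epsilon<\min(1,\gamma/4J)$. With probability tending to $1$, we have $\Theta_m\circ\cG^{jm}\le\epsilon$ for $J_0\le j<J_0+J$. Normalize the corresponding matrices $\mathcal A^m\circ\cG^{jm}$ to have norm one. Each is within $e^{-\gamma m}$ of a matrix of rank one and norm one, and the product of two consecutive ones has norm at least $e^{-3\epsilon m}$. For matrices of rank one and norm one, the norm of a product is the product of the norms of the consecutive pairs. So for large $m$ the product of all $J$ normalized matrices has norm at least
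\[
(e^{-3\epsilon m}-2e^{-\gamma m})^{J-1}-Je^{-\gamma m}\ge e^{-4\epsilon Jm}.
\]
Hence $\|\mathcal A^{(J_0+J)m}\|\ge e^{(L-5\epsilon)Jm-CJ_0m}$, and almost every point satisfies this for infinitely many $m$. Letting $J\to\infty$ proves \eqref{e:goal}. This completes the proof of (SA2) and of Theorem~\ref{t:abs}. \qed

\section{Verification of the hypotheses}

We return to the families \eqref{e:nf}, with $\La$ large. Write covectors as $\xi=(k,\eta)$, where $k$ is dual to $\theta$ and $\eta$ to $y$. Let $r$ be large enough for Lemma~\ref{l:G} at both $\al$ and $1/4$. Multiplicative constants $C$ may depend on $\al$ and on the $C^r$ bounds in (A1), but not on $\La$ or $\de$. The exponents $\gamma,c_0,C_1,C_2$ below do not depend on the $C^r$ norm of the kick $F$ in Theorem~\ref{t:1} or of the modulation $g$ in Theorem~\ref{t:2}.

\subsection{The effect of noise: verification of (H2)}

\begin{lemma}\label{l:noise}
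There is $\gamma\in(0,1]$ such that for all small $\al$ the following hold for both families. If $u$ is uniformly distributed on a small cube of side $2\de$, then
\begin{enumerate}[(a)]
\item for all $x\in X$, $\xi\ne0$ and $t>0$, the covector $\xi'=(k',\eta')=DK(x)^{-\mathsf T}\xi$ satisfies $\mathbb P(|k'|\le t|\xi'|)\le C\de^{-N}t^\gamma$;
\item $W_q(S\circ K)\le C\de^{-N}\La^{-2\al q}$.
\end{enumerate}
Moreover \textup{(H2)} holds when $\La\le B$, with $K_0$ independent of $\La$ and $\ell_0$.
\end{lemma}

\begin{proof}
We have $DS^{-\mathsf T}(k,\eta)=(k,\eta-\La DH^{\mathsf T}k)$. By (A2), on $M$ this matrix has $q$ singular values at least $\La/C$. If $\Xi_*(y)$ is the most expanded $q$-plane, then
\begin{equation}\label{e:sing}
|\wedge^qDS^{-\mathsf T}\,\Xi|\ge(\La/C)^q\,|\langle\Xi,\Xi_*\rangle| .
\end{equation}

\emph{The family of Theorem \ref{t:1}.} The $1$-jet of the kick at $x$ is an affine, uniformly surjective function of $u$, and its linear part stays near the identity. For each $\Xi$ the map $L\mapsto L^{-\mathsf T}\Xi$ is a submersion from $GL(d)$ to $\Gr_i$. Hence the image of $(x,\Xi)$ under $K$ has density at most $C\de^{-N}$ on $X\times\Gr_i$. This gives (a) with $\gamma=1$. It also gives (b) by \eqref{e:sing}, because $|\langle\Xi,\Xi_*\rangle|^{-2\al}$ is integrable over $\Gr_q$ for small $\al$.

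The image of $(x,\Xi)$ under $S\circ K$ has density at most $C\La^C\de^{-N}$. Over $n$ steps, the density of $v$ is at most $e^N$ times that of $v'$. So (H2) holds with $\nu$ the normalized volume.

\emph{The family of Theorem \ref{t:2}.} By \eqref{e:type} and compactness, if $|a|+|\eta|=1$, then at each point the function $a-\langle\eta,F'\rangle$ or one of its derivatives of bounded order is bounded away from zero. The sublevel set form of van der Corput's lemma gives $\gamma\in(0,1]$ such that
\begin{equation}\label{e:vdc}
\int_\T|a-\langle\eta,F'(\phi)\rangle|^{-\gamma'}d\phi\le C(|a|+|\eta|)^{-\gamma'}\qquad(0<\gamma'\le\gamma).
\end{equation}
Since $k'=k-\langle\eta,F'(\phi)\rangle$, this gives (a). Take $2\al\le\gamma$. On $M$ the function $H$ is linear, so $\Xi_*$ is constant and equals $\pm(1,0)+O(1/\La)$. Also $\eta'$ does not depend on $u$. Thus \eqref{e:sing} and \eqref{e:vdc} give (b).

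For (H2), extend $w_1$ to nonzero covectors by homogeneity and put $\varrho=\de/(Cn\La)$. We claim that for $x,x'\in M$ with $|x-x'|\le\varrho$,
\begin{equation}\label{e:shift}
\E\,w_1(f^{j,n}_{u+v};x,\xi)\le e\cdot\E\,w_1(f^{j,n}_{u+v'};x',\xi).
\end{equation}
Indeed, change the noise so that the orbit of $x'$ receives its kicks at the same phases $\phi$ as the orbit of $x$. The difference of the $y$-coordinates then evolves by $e^{\tau A}$. So the required change of the noise is a nonrandom translation, of size at most $\de/n$ at each step. The derivative depends only on the phases $\phi$, and the translated noise has density at most $(1+1/n)^n$ times that of $v'$. This proves \eqref{e:shift}.

Let $\xi$ be a unit covector with $|\eta|\ge c_1$, where $c_1$ is a small constant. After one step it becomes
\[
\xi_1=\tilde\xi-\langle\eta,F'(\phi)\rangle\,\xi_*,\qquad\xi_*=(1,-\La\nabla H),
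\]
where $\tilde\xi$ does not depend on $v_0$. For any invertible matrix $L$, projection onto the line through $L\xi_*$ gives $|L\xi_1|\ge|L\xi_*|\,|a-\langle\eta,F'(\phi)\rangle|$ with $a$ independent of $v_0$. By \eqref{e:vdc},
\begin{equation}\label{e:dir}
\int|L\xi_1|^{-2\al}dv_0\le C|L\xi_*|^{-2\al}.
\end{equation}
Divide the range of $v_0$ into at most $C\La/\varrho$ intervals, on each of which the image of $x$ moves by at most $\varrho/2$. On each interval use \eqref{e:shift} to replace this image by a fixed nearby point $x'$. The remaining derivative $L$ is then independent of $v_0$, and \eqref{e:dir} applies. Finally average $x'$ over the part of a ball of radius $\varrho/2$ that lies in $M$. This gives the bound in (H2) with $j=1$, where $\nu$ is normalized volume on $M$ times the point mass at the direction of $\xi_*$.

If $|\eta|<c_1$, then $|k'|\ge1/2$. After the shear, the normalized covector has $\eta$-component at least $c_1$. We apply the same argument at the second step and obtain the bound with $j=2$.
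\end{proof}

\subsection{Mixing at the first scale: verification of (H3)}

Let $\Pi_0$ denote averaging over $\theta$. Let $\Gamma_R$ be the Fourier projection onto $\{|\eta|>R\max(1,|k|)\}$. In the next lemma the control is distributed as in Lemma~\ref{l:noise}.

\begin{lemma}\label{l:cone}
There is $c_0>0$, independent of $\al$, such that for all $\rho$ and all $R\ge1$,
\begin{equation}\label{e:cone}
(\E\|\Gamma_RK_*\rho\|^2)^{1/2}\le C\de^{-N}R^{-c_0}\|\rho\| .
\end{equation}
If $\al\le c_0/8$, then for $\rho\in\cH$,
\begin{equation}\label{e:shear}
(\E\|(1-\Pi_0)S_*K_*\rho\|^2)^{1/2}\le C\de^{-N}\La^{-\al/2}\|\rho\| .
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{e:cone} in $H^{-1/4}$. For small $t$, let $b_\infty$ be $|\xi|^{-1/2}$ times an angular cutoff that equals $1$ on $\{|k|\le t|\xi|\}$ and $0$ on $\{|k|\ge2t|\xi|\}$. Apply Lemma~\ref{l:G} with $M'=X$ and $B=Ct^{-r}$. By Lemma~\ref{l:noise}(a), for $R\ge1/t$,
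\[
\E\|\Gamma_RK_*\rho\|_{-1/4}^2\le C\de^{-N}t^\gamma\|\rho\|_{-1/4}^2+Ct^{-C_1}\|\rho\|^2_{-1/2}.
\]
Put $R_0=t^{-2C_1-2}$. If $\rho$ has only frequencies above $R_0$, the last term is at most $Ct\|\rho\|_{-1/4}^2$. If $\rho$ has only frequencies up to $R_0$, then
\[
\|\Gamma_RK_*\rho\|_{-1/4}\le CR^{-1/4}\|\rho\|_0\le C(R_0/R)^{1/4}\|\rho\|_{-1/4}.
\]
Choosing $t$ so that $R=R_0^2$ proves \eqref{e:cone} in $H^{-1/4}$. The operators $\Gamma_RK_*$ are uniformly bounded on $H^1$. Interpolation gives \eqref{e:cone} for all $0<\al\le1/4$, with at least $4/5$ of the exponent.

For \eqref{e:shear}, let $\zeta(y)\in[0,1]$ be a cutoff that equals $1$ on $\cD$ and is supported where $DH$ has rank $q$. Then
\[
(1-\Pi_0)S_*K_*\rho=\zeta S_*(1-\Pi_0)K_*\rho .
\]
The operator $S_*$ multiplies the $k$th Fourier mode in $\theta$ by $e^{-2\pi i\La k\cdot H(y)}$. Let $k\ne0$, and let $\varphi(y)$ have frequencies at most $R|k|$. One integration by parts gives
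\[
\Big|\int\zeta e^{-2\pi i\La k\cdot H}\varphi\,\psi\,dy\Big|\le\frac{C}{\La|k|}\|\varphi\|_0\big(R|k|\,\|\psi\|_0+\|\psi\|_1\big).
\]
We also have $\|\varphi\|_0\le CR|k|\,\|\varphi e^{2\pi ik\cdot\theta}\|_{-1}$. Hence $\zeta S_*(1-\Pi_0)(1-\Gamma_R)$ has norm at most $CR^2/\La$ on $H^{-1}$. Its norm on $L^2$ is at most $1$, so its norm on $H^{-\al}$ is at most $C(R^2/\La)^\al$. Similarly, $\zeta S_*$ has norm at most $C\La^\al$ on $H^{-\al}$. With $R=\La^{1/4}$, the left side of \eqref{e:shear} is at most $C(\La^{-\al/2}+\de^{-N}\La^{\al-c_0/4})\|\rho\|$.
\end{proof}

\begin{proposition}\label{p:base}
Let $\al\le c_0/8$ and $\kappa_1=(1+\kappa)/2$. There is $C_2$ such that, if $\de$ is small, $\La\ge\de^{-C_2}$, and $v$ is noise of size $\de$, then for every sequence $u$ of small controls and every $n$,
\[
Q(f^{0,n}_{u+v})\le\de^{-C_2}\kappa_1^{2n}.
\]
\end{proposition}

\begin{proof}
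For $\rho\in\cH$, let $|\rho|_*$ be the supremum of $|\int\psi(y)\rho|$ over $1$-Lipschitz functions $\psi$ on $\cD$. We may take $\psi(0)=0$, so $|\rho|_*\le C\|\rho\|$. By (A3), the function $\Pi_0(\psi\circ K)$ is $\kappa$-Lipschitz on $\cD$. Since $S$ does not change $y$, splitting $\rho$ into $\Pi_0\rho$ and $(1-\Pi_0)\rho$ gives, for $f=S\circ K$,
\[
|f_*\rho|_*\le\kappa|\rho|_*+C_3\|(1-\Pi_0)\rho\| .
\]
Also $\Pi_0f_*\rho=\Pi_0K_*\rho$, and its Fourier coefficient at $(0,\eta)$ is at most $C|\eta|\,|f_*\rho|_*$. Therefore
\[
\|\Pi_0f_*\rho\|\le\|\Gamma_RK_*\rho\|+L\,|f_*\rho|_*,\qquad L=CR^d .
\]
Choose $R$ so that the constant in \eqref{e:cone} equals $1/8$. Let $\epsilon$ be the constant in \eqref{e:shear}. If $C_2$ is large, then $\epsilon L\to0$ as $\de\to0$.

Take $\rho\in\cH$ with $\|\rho\|=1$, and put $\rho^{(j)}=(f^{0,j}_{u+v})_*\rho$. Let $a_j$, $b_j$, $e_j$ be the root mean squares of $\|\rho^{(j)}\|$, $|\rho^{(j)}|_*$ and $\|(1-\Pi_0)\rho^{(j)}\|$. We have shown that
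\[
e_{j+1}\le\epsilon a_j,\qquad b_{j+1}\le\kappa b_j+C_3e_j,\qquad a_{j+1}\le\tfrac14a_j+Lb_{j+1}.
\]
For a suitable constant $C_4$, the inequalities
\[
b_j\le C_4\kappa_1^j,\qquad a_j\le2LC_4\kappa_1^j,\qquad C_3e_j\le(\kappa_1-\kappa)C_4\kappa_1^j
\]
hold for $j=0$. They pass from $j$ to $j+1$ because $\kappa_1\ge1/2$ and $2C_3\epsilon L\le(\kappa_1-\kappa)\kappa_1$. Finally $(2LC_4)^2\le\de^{-C_2}$ if $C_2$ is large and $\de$ is small.
\end{proof}

\subsection{Proof of Theorems \ref{t:1} and \ref{t:2}}

By countable intersection it suffices to treat one small $\al$ and one interval $I$. Enlarge $C_2$ to an integer at least $(N+1)/\al^2$. For an integer $i$, let $\cP_i$ be the box of all parameters $p$ with $e^i\le\La\le e^{i+1}$. Associate with a large $i$ the level $\ell$ for which $C_2s_\ell\le i<C_2s_{\ell+1}$, and the rates
\[
\chi=\min(1,-2\log\kappa_1),\qquad\chi'=(2\al q-\al^2)\,i .
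\]
Let $\mathcal S$ be the set of kicks $F\in\cU$ (for Theorem~\ref{t:2}, of modulations $g$) such that \eqref{e:star} holds on $\cP_i$ for all large $i$. The function $\Phi_n$ depends only on the maps $G_z|_M$, and it depends on them continuously. So for fixed $n$ and $i$ the inequality in \eqref{e:star} is a closed condition, and $\mathcal S$ is a Borel set.

To prove prevalence in Theorem~\ref{t:1}, we use the law of $\sum_\ell g_\ell(z)\cdot V(x)$. Fix any $F_0$, put $F_\ell=F_0+\sum_{j<\ell}g_j\cdot V$, and let $F_\infty$ be the limit. Fix an integer $C_*$. Condition on the levels below $\ell$, and suppose that
\begin{equation}\label{e:ev}
F_\ell\in\cU\qquad\text{and}\qquad\|F_\ell\|_{C^r}\le C_*\text{ over }3\cD .
\end{equation}
Form the family \eqref{e:nf} from $F_\ell$. Take $\ell_0=\ell$ and $\cP=\cP_i$, for any $i$ associated with $\ell$. If $\ell$ is large in terms of $C_*$, the hypotheses of Theorem~\ref{t:abs} hold:
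\begin{itemize}
\item (H1) holds because $C\La^{r+1}\le\exp(s_{\ell+1}^2)$.
\item (H2) is part of Lemma~\ref{l:noise}.
\item The first bound in (H3) follows from Proposition~\ref{p:base}, since $\de_\ell^{-C_2}\le\de_{\ell+1}^{-1}$. The second follows from Lemma~\ref{l:noise}(b) and submultiplicativity, since $C\de_\ell^{-N}\le e^{\al^2i}$.
\end{itemize}
On $M$, the maps $G_z$ of Theorem~\ref{t:abs} are those produced by the kick $F_\infty$. By Proposition~\ref{p:det}, the probability that \eqref{e:ev} holds while \eqref{e:star} fails for one of these $i$ is at most $3C_2s_{\ell+1}\de_{\ell+1}$. This is summable in $\ell$. If $F_\infty\in\cU$, then \eqref{e:ev} holds for some $C_*$ and all large $\ell$. By the Borel--Cantelli lemma, almost surely $F_\infty\in\mathcal S$ or $F_\infty\notin\cU$. As $F_0$ was arbitrary, almost every $F\in\cU$ lies in $\mathcal S$. For Theorem~\ref{t:2}, the same argument applies to an arbitrary function plus $\sum_\ell g_\ell$.

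For elements of $\mathcal S$, Section~\ref{ss:SA} gives (SA1)--(SA4) and \eqref{e:exp} for all large $\La$. The entropy $h_\mu$ equals the sum of the positive exponents. The Jacobian is bounded above and below independently of $\La$, so $|\sum\lambda_j|\le C$. By \eqref{e:exp},
\[
h_\mu\ge\sum_{j\le d-q}\lambda_j\ge\frac{\chi'}{2\al}-C\ge(q-\al)\log\La
\]
for large $\La$. On the other hand, $DS$ differs from the identity by a matrix of rank $q$, so $\|\wedge^jDG_z\|\le C\La^q$ for every $j$. Thus $h_\mu\le q\log\La+C$. Each exponent is at most $\log\La+C$, so at least $q$ of them are positive.

In Theorem~\ref{t:2}, the inequality $|y_{j+1}|\le\|e^{\tau A}\|(|y_j|+\sup|F|)$ shows that every orbit enters $M$. \qed

\appendix
\section{Proof of Lemma \ref{l:G}}

Lift $f$ to $\R^d$ and regard $\rho$ as a periodic function. Let $\mathcal K$ be the inverse Fourier transform of $b$ on $\R^d$. A dyadic decomposition gives the usual kernel bounds
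\[
|\nabla^j\mathcal K(t)|\le CB\,|t|^{2\al-d-j}(1+|t|)^{-2}\qquad(0\le j\le2).
\]
By a change of variables,
\[
\sum_\xi b(\xi)|\widehat{f_*\rho}(\xi)|^2=\int_X\int_{\R^d}\mathcal K(f(x)-f(x'))\,\rho(x')\overline{\rho(x)}\,dx'\,dx .
\]
Put $t=x-x'$ and $\mathcal R(x,x')=\mathcal K(f(x)-f(x'))-\mathcal K(Df(x)t)$. Both arguments of $\mathcal K$ have length at least $|t|/CB$, and they differ by $O(B|t|^2)$. For $|t|\le B^{-3}/C$, the mean value theorem gives
\[
|\mathcal R|+|\nabla_x\mathcal R|+|\nabla_{x'}\mathcal R|\le B^C|t|^{2\al-d}(1+|t|)^{-1}.
\]
For larger $|t|$ the same bound holds for the two terms of $\mathcal R$ separately. The right side is integrable in $t$. By Schur's test, the operator with kernel $\mathcal R$ and its adjoint map $L^2$ to $H^1$ with norm at most $B^C$. By duality and interpolation, it maps $H^{-1/2}$ to $H^{1/2}$ with norm at most $B^C$.

The kernel $\E\,\mathcal K(Df(x)t)$ defines the pseudodifferential operator $\operatorname{Op}(a)$ with symbol
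\[
a(x,\xi)=\E\big[|\det Df(x)|^{-1}b(Df(x)^{-\mathsf T}\xi)\big].
\]
Therefore
\begin{equation}\label{e:op}
\E\sum_\xi b(\xi)|\widehat{f_*\rho}(\xi)|^2=\operatorname{Re}\langle\operatorname{Op}(a)\rho,\rho\rangle+O\big(B^C\|\rho\|_{-1/2}^2\big).
\end{equation}
The symbol $a$ has order $-2\al$ and is homogeneous for $|\xi|\ge CB$. Its seminorms of order less than $r$ are at most $B^C$.

Let $\zeta(x)\in[0,1]$ equal $1$ on $M'$ and vanish outside the $B^{-C'}$-neighborhood of $M'$. Let $\zeta_1(\xi)\in[0,1]$ vanish for $|\xi|\le CB$ and equal $1$ for $|\xi|\ge2CB$. Replacing $a$ by $\zeta a$ does not change \eqref{e:op}, because $\zeta\rho=\rho$. The symbol $(1-\zeta_1)\zeta a$ has order $-1$ with seminorms at most $B^C$, so it contributes only to the error term. If $C'$ is large, then
\[
\tilde a(x,\xi)=\zeta_1(\xi)\big[(W+B^{-1})|\xi|^{-2\al}-\zeta(x)a(x,\xi)\big]\ge0 .
\]
The sharp G{\aa}rding inequality \cite[Theorem 18.1.14]{H} states that a nonnegative symbol $\tilde a$ of order $-2\al$ satisfies
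\[
\operatorname{Re}\langle\operatorname{Op}(\tilde a)\rho,\rho\rangle\ge-C(\tilde a)\|\rho\|^2_{-\al-1/2},
\]
where $C(\tilde a)$ is bounded by a fixed seminorm of $\tilde a$. For large $r$ this seminorm is at most $B^C$. This proves the first assertion.

For the second, take $b(\xi)=|\xi|^{-2\al}$ for $|\xi|\ge1$ and $b(0)=1$. Let $\varphi$ be smooth and supported in the interior of $M$, and let $\xi\in\Z^d\setminus\{0\}$. Let $\rho$ be $\varphi e^{2\pi ij\xi\cdot x}$, corrected by a rapidly decaying multiple of a fixed bump function so that $\rho\in\cH$. As $j\to\infty$,
\[
\|\rho\|^2\sim|j\xi|^{-2\al}\|\varphi\|_0^2,\qquad\langle\operatorname{Op}(a)\rho,\rho\rangle=\int a(x,j\xi)|\varphi|^2dx+o(j^{-2\al}),\qquad\|\rho\|_{-1/2}^2=O(j^{-1}).
\]
By \eqref{e:op},
\[
\int\E\,w_1(f;x,\xi/|\xi|)\,|\varphi|^2dx\le Q(f)\|\varphi\|_0^2 .
\]
Since $\varphi$ is arbitrary and rational directions are dense, $W_1(f)\le Q(f)$. \qed

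\end{document}
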